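\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ext}{\operatorname{ext}}
\newcommand{\dend}{\operatorname{end}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\alg}{\operatorname{alg}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\LL}{\Lambda}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
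\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\into}{\hookrightarrow}
\newcommand{\onto}{\twoheadrightarrow}

\begin{document}

\title{Tame representation type is open}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the tame members of any family of finite-dimensional algebras over a noetherian base form a Zariski open set. This settles the Tame-Open Conjecture, in every characteristic and over the integers. Consequently, the representation type of a $d$-dimensional algebra is detected by its modules up to a dimension which depends only on $d$. We also prove that only finitely many functions count the one-parameter families of the tame algebras of dimension $d$.
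\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\parskip2mm

\section{Introduction}

\subsection{Representation type in families}
Drozd's theorem \cite{D} divides the finite-dimensional algebras over an algebraically closed field into tame and wild ones. An algebra is tame if, in each dimension, its indecomposable modules lie in finitely many one-parameter families. We count representation-finite algebras as tame.

Gabriel \cite{Ga} proved that the representation-finite algebras form an open subset of the variety $\alg_d$ of $d$-dimensional algebras. For tame type, Gei{\ss} \cite{G} showed that an algebra with a tame degeneration is tame. Crawley-Boevey \cite{CB3} extended this to families of factor algebras whose general members are isomorphic to each other. This is the main tameness criterion in the work of Gei{\ss}, Labardini-Fragoso and Schr\"oer \cite{GLS} on the representation type of Jacobian algebras.

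Behind these results lies the fact that the wild algebras form a \emph{countable} union of closed subsets, one for each dimension of modules. It has remained unknown whether finitely many of these subsets suffice. Drozd and Greuel \cite{DG} expected that they do, and Han \cite{Ha} calls this the \emph{Tame-Open Conjecture}. Kasjan \cite{K1} showed that it is equivalent to the finite axiomatizability of tameness. He proved it for strongly simply connected algebras \cite{K2}; see also \cite{KS}. Very recently, Chen, Chen, Wen and Xia \cite{CCWX} characterized tame algebras in terms of the Auslander--Reiten translation. Like the definition, their criterion imposes a condition in every dimension.

\subsection{Openness of tame type}
Our first main result proves the conjecture.

\begin{thm}\label{thmopen}
Let $R$ be a commutative noetherian ring, and let $A$ be an $R$-algebra which is finitely generated as an $R$-module. Then
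\[
\{\mathfrak p\in\Spec R \mid A\otimes_R\overline{\kappa(\mathfrak p)}\text{ is tame}\}
\]
is open in $\Spec R$.
\end{thm}

\begin{coro}\label{coromain}
For each $d\ge1$ the following hold:
\begin{itemize}
\item[(i)] There are finitely many integer polynomials in the structure constants such that a $d$-dimensional algebra over any algebraically closed field is wild if and only if they all vanish. In particular, tameness in dimension $d$ is finitely axiomatizable.
\item[(ii)] There is an integer $N(d)$, independent of the field, such that a $d$-dimensional algebra is tame as soon as its indecomposable modules of dimension at most $N(d)$ lie in finitely many one-parameter families.
\item[(iii)] A ring with additive group $\ZZ^d$ is tame over $\mathbb C$ if and only if it is tame over $\overline{\mathbb F}_p$ for all but finitely many primes $p$.
\end{itemize}
\end{coro}

Our proof does not give an explicit value for $N(d)$. Note that the theorem is not a formal consequence of semicontinuity. The finitely presented algebra $\mathbb C\langle x^{\pm1},y^{\pm1}\rangle/(xy-qyx)$ has two-parameter families of finite-dimensional simple modules when $q$ is a root of unity, and no non-zero finite-dimensional modules otherwise.

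\subsection{The number of one-parameter families}
For a tame algebra $\LL$, let $\mu_\LL(n)$ be the least number of one-parameter families needed to cover all but finitely many indecomposable modules of dimension $n$. Recall that $\LL$ is \emph{domestic} if $\mu_\LL$ is bounded, and of \emph{polynomial growth} if $\mu_\LL$ is bounded by a polynomial. Our second main result controls all values of $\mu_\LL$ at once.

\begin{thm}\label{thmmu}
The tame locus of the $\ZZ$-scheme $\alg_d$ is a finite union of locally closed subsets on each of which the function $\mu_\LL$ does not depend on $\LL$. Thus only finitely many functions $\mu_\LL$ occur in dimension $d$. The domestic algebras form a constructible set, and so do the algebras of polynomial growth.
\end{thm}

\subsection{Jacobian algebras}
Let $\cP(Q,S)$ be the Jacobian algebra of a quiver $Q$ with potential $S$. The criterion of \cite[Section~6]{GLS} passes from the lowest order part of $S$ to $S$ itself, along a line of isomorphic algebras. For finite-dimensional Jacobian algebras we can now move in every direction. We need no assumption on $Q$ and no non-degeneracy of $S$.

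\begin{coro}\label{corojac}
Let $Q$ be a quiver and let $N\ge1$. The condition that $\cP(Q,S)$ is tame and of dimension at most $N$ is an open condition, defined over $\ZZ$, on the coefficients of the cycles of length at most $N+1$ in $S$.
\end{coro}

\subsection{Why is tameness open?}
Consider an order over a discrete valuation ring whose generic fibre is tame. Assume that the two fibres have matching lists of indecomposable modules, with matching dimensions of homomorphism spaces, up to the dimension of the algebra. We show by induction on $n$ that the lists match in every dimension $n$. We measure the difference between the fibres by $\ell$-adic vanishing cycles.

The induction step has two parts. First, pushout constructions show that the stack of $n$-dimensional modules, equipped with at most two homomorphisms from smaller modules, has no vanishing cohomology. Second, the indecomposables over the generic fibre depend on at most one parameter. This confines the top weight part of any discrepancy between the fibres to three consecutive degrees. We prove that a discrepancy which two homomorphisms cannot detect needs at least four degrees.

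Several ingredients have well known ancestors. Recovering injections from arbitrary homomorphisms is Lov\'asz's counting argument \cite{Lo}. Our pushout computations are cohomological versions of counts familiar from Hall algebras, compare \cite{Ri}. The degree estimate was suggested by the acyclicity lemma of Peskine and Szpiro \cite{PS}, and we use exterior powers in the manner of Kimura \cite{Ki}.

\subsection{}
Section~\ref{secprelim} collects what we need on tame algebras and homogeneous tubes. Section~\ref{secacyclic} contains the degree estimate, which involves no representation theory. In Section~\ref{secatlas} we formulate the induction hypothesis and stratify the stacks of modules. The pushout computations are in Section~\ref{sechoms}, and the induction step is completed in Section~\ref{secstep}. Section~\ref{secproofs} provides the induction base and derives the results stated above.

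\section{Preliminaries}\label{secprelim}

\subsection{Families of modules}\label{secfamilies}
Modules are finite-dimensional left modules. We write $\hom(X,Y)$, $\dend(Y)$ and $\ext^1(X,Y)$ for the dimensions of $\Hom(X,Y)$, $\End(Y)$ and $\Ext^1(X,Y)$. A \emph{family} of modules over a scheme or stack $T$ is a vector bundle with an action of the algebra. Properties of its members always refer to geometric points of $T$.

For two families $X$ and $Y$, the spaces $\Hom(X_t,Y_t)$ are the pointwise kernels of a map of vector bundles. We use the following consequences throughout.
\begin{itemize}
\item The function $\hom(X_t,Y_t)$ is upper semicontinuous.
\item If it is constant and $T$ is reduced, then these spaces form a vector bundle whose formation commutes with base change. In this case homomorphisms and isomorphisms between fibres extend locally.
\item If $T$ is the spectrum of a complete discrete valuation ring with algebraically closed residue field and $\dend(Y_t)$ is constant, then every direct sum decomposition of the closed fibre lifts to $Y$.
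\end{itemize}

\subsection{The wild locus}
Let $\LL$ be a finite-dimensional algebra over an algebraically closed field, and let $\Rep_n(\LL)$ be its variety of $n$-dimensional modules. It is a standard consequence of Drozd's theorem, see \cite{G,CB3}, that $\LL$ is tame if and only if
\begin{equation}\label{eqtame}
\dim\{Y\in\Rep_n(\LL)\mid \dend(Y)\ge e\}\le n^2-e+n \qquad(1\le e\le n^2)
\end{equation}
for all $n$. Indeed, if the indecomposables of dimension at most $n$ depend on at most one parameter, then the modules of dimension $n$ depend on at most $n$ parameters. For a wild algebra the number of parameters grows quadratically. In particular, tameness is unaffected by extensions of algebraically closed fields.

\begin{lemma}\label{lemWn}
Let $R$ and $A$ be as in Theorem~\ref{thmopen}. The set $W_n\subseteq\Spec R$ where \eqref{eqtame} fails for the given $n$ is closed.
\end{lemma}

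\begin{proof}
The set is constructible by Chevalley's theorem. To see that it is stable under specialization, we may assume that $R$ is a discrete valuation ring. Each irreducible component of $\{\dend\ge e\}$ over the generic point is $\GL_n$-stable, and every module over the generic fibre contains an $A$-stable lattice. Hence, after extending $R$, the closure of the component meets the special fibre. It does so in a set of the same dimension, on which $\dend\ge e$.
\end{proof}

\subsection{Auslander--Reiten theory}
Let $\tau$ be the Auslander--Reiten translation, see \cite{ARS}. A \emph{homogeneous tube} is a component of the Auslander--Reiten quiver consisting of modules $T_1,T_2,\ldots$ with almost split sequences $0\to T_j\to T_{j-1}\oplus T_{j+1}\to T_j\to0$, where $T_0=0$. The module $T_1$ is its \emph{mouth}. There are non-split exact sequences $0\to T_j\to T_{j+1}\to T_1\to0$. The multiplicity of $T_j$ as a direct summand of a module $X$ equals
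\begin{equation}\label{eqmult}
2\hom(X,T_j)-\hom(X,T_{j-1}\oplus T_{j+1})
=2\hom(T_j,X)-\hom(T_{j-1}\oplus T_{j+1},X).
\end{equation}

Let $\cM$ be a family over a smooth curve, and let $x$ be a point with local parameter $t$. We put $M_x[j]:=\cM\otimes\mathcal O_x/(t^j)$ and $M_x:=M_x[1]$.

\begin{thm}[Crawley-Boevey \cite{CB1}, {\cite[Section~5]{CB2}}]\label{thmCB}
Let $\LL$ be tame and let $n\ge1$. There are finitely many families $\cM$ over open subsets of the affine line such that all but finitely many indecomposable modules of dimension at most $n$ are of the form $M_x[j]$. They can be chosen so that each functor $\cM\otimes-$ preserves indecomposability, non-isomorphy and almost split sequences.
\end{thm}

\begin{thm}[Hoshino \cite{Ho}]\label{thmHo}
Let $\LL$ be connected and representation-infinite. Every indecomposable module $M$ with $\tau M\cong M$ lies in a homogeneous tube.
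\end{thm}

Let $\Ext^1_{<m}(X,Y)\subseteq\Ext^1(X,Y)$ consist of the classes whose pullback along every homomorphism $I\to X$ with $\dim I<m$ is zero. These are the short exact sequences on which all such functors $\Hom(I,-)$ are exact. They form an exact structure, so $\Ext^1_{<m}$ has the usual long exact sequences with respect to them \cite{AS}.

\begin{lemma}\label{lemtangent}
Let $Y$ be indecomposable with $\dim Y=\dim\tau^{-1}Y=m$. If $\Ext^1_{<m}(Y,Y)$ is non-zero, then $\tau Y\cong Y$, and this space is spanned by an almost split sequence.
\end{lemma}

\begin{proof}
The Auslander--Reiten formula $\Ext^1(X,Y)\cong D\underline{\Hom}(\tau^{-1}Y,X)$ is natural in $X$. Thus a class in $\Ext^1_{<m}(Y,Y)$ is a linear form on $\Hom(\tau^{-1}Y,Y)$ which kills all maps factoring through a module of dimension less than $m$. Every non-bijective map factors in this way, namely through its image. If the class is non-zero, then $\tau^{-1}Y\cong Y$ and the class is a non-zero linear form on $\End(Y)/\operatorname{rad}\End(Y)$.
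\end{proof}

\subsection{Pencils}
\begin{defi}
Let $A$ be an algebra over a base ring. A \emph{pencil} of rank $m$ consists of a smooth separated algebraic space $C$ of finite type over the base, whose geometric fibres are irreducible curves, and a family $\cM$ of rank $m$ on an \'etale cover $U\to C$. We require that the isomorphism class $M_x$ depends only on the image $x$ in $C$, and that the following hold:
\begin{itemize}
\item[(p1)] The $M_x$ are indecomposable, $\dend(M_x)$ is constant on $C$, and $M_x\not\cong M_y$ for different points $x,y$ of a geometric fibre;
\item[(p2)] The sequences $0\to M_x\to M_x[2]\to M_x\to0$ are almost split;
\item[(p3)] In each geometric fibre, $\hom(I,M_x)$ is independent of $x$ whenever $\dim I<m$.
\end{itemize}
\end{defi}

These conditions only involve modules of bounded dimension. Nevertheless they determine entire tubes.

\begin{lemma}\label{lemtube}
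For a pencil of rank $m$ over an algebraically closed field the following hold:
\begin{itemize}
\item[(a)] The modules $M_x[j]$ with $j\ge1$ form a homogeneous tube with mouth $M_x$.
\item[(b)] $\dim\Ext^1_{<m}(M_x[j],M_x[j])\le j$.
\item[(c)] For each module $X$ there are integers $\rho(X)$ and $\rho'(X)$ such that, for all $x$ and $j$,
\begin{align*}
\hom(X,M_x[j])&=j\rho(X)+\textstyle\sum_i a_i\min(i,j),\\
\hom(M_x[j],X)&=j\rho'(X)+\textstyle\sum_i a_i\min(i,j),
\end{align*}
where $a_i$ is the multiplicity of $M_x[i]$ as a direct summand of $X$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $M=M_x$ and $M[j]=M_x[j]$. The block of $M$ contains all $M_y$, so it is representation-infinite. By (p2) and Theorem~\ref{thmHo}, we have $M=T_i$ in some homogeneous tube. Suppose that $i\ge2$. No $M_y$ has $T_{i-1}$ as a summand, so \eqref{eqmult} gives
\[
\hom(M,M_y)=2\hom(T_{i-1},M_y)-\hom(T_{i-2},M_y).
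\]
This is constant by (p3). Hence $M_y\cong M$ for all $y$ near $x$, contrary to (p1). Thus $M=T_1$.

Write $E=\Ext^1_{<m}$. By (p3), the sequences $\varepsilon_j\colon 0\to M[j]\to M[j+1]\to M\to0$ belong to $E$. They do not split, since the pushout of $\varepsilon_j$ along $M[j]\to M$ is $\varepsilon_1$. We claim that $\varepsilon_j$ spans $E(M,M[j])$. For $j=1$ this is Lemma~\ref{lemtangent}. For $j>1$ consider the exact sequence
\[
\End(M)\to E(M,M[j-1])\to E(M,M[j])\to E(M,M).
\]
The first map sends $1$ to $\varepsilon_{j-1}$, so it is onto by induction. Hence the last map is injective, which proves the claim. Part (b) follows by half exactness in the first variable.

If $\dim I<m$, then \eqref{eqmult} gives $\hom(I,T_j)=j\hom(I,T_1)$. So the non-split sequence $0\to T_j\to T_{j+1}\to M\to0$ belongs to $E$. By the claim, $T_j\cong M[j]$ implies $T_{j+1}\cong M[j+1]$. This proves (a).

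The space $\Hom(X,M_x[j])$ is the kernel of the reduction modulo $t^j$ of a map of vector bundles on the curve. Let $\rho(X)$ be the generic dimension of the kernel, and let $b_i$ be the number of elementary divisors $t^i$ at $x$. Then $\hom(X,M_x[j])=j\rho(X)+\sum_ib_i\min(i,j)$. Now \eqref{eqmult} shows that $b_i=a_i$. The second formula is proved in the same way.
\end{proof}

The proof of (c) uses only (a). Hence the families in Theorem~\ref{thmCB} satisfy (p3), and they become pencils after removing finitely many points.

\section{An acyclicity criterion}\label{secacyclic}

\subsection{Vanishing cohomology}
Until the end of Section~\ref{secstep}, let $O$ be a complete discrete valuation ring with finite residue field. Let $k$ and $K$ be algebraic closures of its residue field and of its field of fractions.

Stacks are algebraic stacks of finite type over $O$ with affine stabilizers. Locally closed subsets carry the reduced structure. We replace $O$ by finite extensions whenever convenient. In particular, we may assume that the finitely many reduced stacks under discussion have geometrically reduced generic fibres.

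Fix a prime $\ell$ invertible in $O$. We use the categories $D^-_c(\fX,\Ql)$ with the operations $f^*$, $f_!$ and $\otimes$, all derived, together with base change and the K\"unneth formula \cite{LO,LZ}. For $f\colon\fX\to\Spec O$ and $\cF\in D^-_c(\fX,\Ql)$, let $V^i(\fX,\cF)$ be the cohomology of the cone of the specialization map of $f_!\cF$. Thus there is a long exact sequence
\begin{equation}\label{eqV}
\cdots\to H^i_c(\fX_k,\cF)\to H^i_c(\fX_K,\cF)\to V^i(\fX,\cF)\to H^{i+1}_c(\fX_k,\cF)\to\cdots.
\end{equation}
We call $\cF$ \emph{acyclic} if $V^*(\fX,\cF)=0$. We put $V^i(\fX):=V^i(\fX,\Ql)$, and we call $\fX$ \emph{acyclic} if $V^*(\fX)=0$.

An open substack and its closed complement give a long exact sequence for $V^*$, as they do for $H^*_c$. Products over $O$ of acyclic stacks are acyclic. We also need the following principle.
\begin{itemize}
\item[$(*)$] Let $\pi\colon\fX'\to\fX$ be a morphism such that the sheaves $R^i\pi_!\Ql$ are direct sums of Tate twists of $\Ql$, not all zero. Then $\fX'$ is acyclic if and only if $\fX$ is acyclic.
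\end{itemize}
This follows from the Leray spectral sequence, in which the term of highest bidegree survives. It applies to affine bundles, Grassmann bundles and $\mathbb G_m$-torsors.

Fix an isomorphism $\Ql\cong\mathbb C$ and an element $\sigma$ of the Galois group lifting the geometric Frobenius of the residue field $\mathbb F_q$. The part of \emph{weight} $u$ of a cohomology group is the sum of the generalized eigenspaces of $\sigma$ for eigenvalues of absolute value $q^{u/2}$. On extending $O$ we replace $\sigma$ and $q$ by corresponding powers. We write $V^i_u$ for the weight $u$ part of $V^i$. Passing to it preserves exact sequences. By Deligne \cite{De}, $H^i_c(\fX_k,\Ql)$ has weights between $-\infty$ and $i$, and these are non-negative if $\fX_k$ is an algebraic space.

\begin{lemma}\label{lemcurve}
Let $C$ be an algebraic space of finite type over $O$ such that $C_K$ is a finite union of points and rational curves. Then $V^i(C)$ has weights at most $i+1$. If $w$ is the largest weight occurring in $V^*(C)$, then $V^i_w(C)=0$ for $i>w+1$.
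\end{lemma}

\begin{proof}
The group $H^i_c(C_K)$ has weight $0$ for $i\le1$, has weight $2$ for $i=2$, and vanishes for $i>2$. So the first claim follows from \eqref{eqV}. If $\delta=\dim C_k\ge2$, then $w=2\delta$ and $V^i(C)=0$ for $i\ge2\delta$. If $\dim C_k\le1$, then all weights are non-negative, $V^2(C)$ has weight $2$, and $V^i(C)=0$ for $i>2$.
\end{proof}

\subsection{The criterion}
Let $\varphi_1,\ldots,\varphi_r$ be maps of vector bundles on a stack $\fX$. Let $\fH_a\to\fX$ be the total space of the kernel of $\varphi_a$, and let $h_a$ be the dimension of its fibres. For $c\in\ZZ^r$ put
\[
\fX_c:=\{h_1=c_1,\ldots,h_r=c_r\}.
\]

\begin{prop}\label{propcriterion}
Let $w$ be a real number, and assume the following:
\begin{itemize}
\item[(i)] The stacks $\fX$, $\fH_a$ and $\fH_a\times_\fX\fH_b$ are acyclic for all $a,b$, including $a=b$;
\item[(ii)] The weights of $V^i(\fX_c)$ are at most $\min(w,i+1)$, for all $i$ and $c$;
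\item[(iii)] $V^i_w(\fX_c)=0$ for all $c$ and all $i>w+1$.
\end{itemize}
Then $V^*_w(\fX_c)=0$ for all $c$.
\end{prop}

\begin{proof}
Conditions (ii) and (iii) pass to locally closed unions of the $\fX_c$. For each such union, $V^*_w$ is concentrated in the degrees $w-1$, $w$, $w+1$. In particular, the hypotheses hold for every subset of the $\varphi_a$.

\emph{Step 1: The case $r=1$.}
Write $h=h_1$. Fix $m\ge0$, and let $\fY$ be the open substack $\{h\le m\}$. It suffices to show that $V^*_w(\fY)=0$.

Let $\pi\colon\mathbb P(\fH_1)\to\fX$ be the projectivization, and put $\cB=\pi_*\Ql$. By (i) and $(*)$, the complexes $\Ql$, $\cB$ and $\cB\otimes\cB$ are acyclic. The powers of the hyperplane class define a map, and we put
\[
\cK:=\operatorname{Cone}\Bigl(\bigoplus_{j=0}^m\Ql(-j)[-2j]\to\cB\Bigr).
\]
Then $\cK\otimes\cK$ is acyclic. By the projective bundle formula,
\[
\cK|_{\fX_c}\cong
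\begin{cases}
\bigoplus_{c\le j\le m}\Ql(-j)[-2j+1]&\text{if }c\le m,\\
\bigoplus_{m<j<c}\Ql(-j)[-2j]&\text{if }c>m.
\end{cases}
\]
The second line and (ii) show that $V^i(\fX\setminus\fY,\cK\otimes\cK)$ has weights at most $i+1$. By acyclicity, $V^i(\fY,\cK\otimes\cK)\cong V^{i-1}(\fX\setminus\fY,\cK\otimes\cK)$ has weights at most $i$.

On $\fY$, the complex $\cB$ lives in degrees at most $2m-2$. So the top cohomology sheaf of $\cK\otimes\cK$ on $\fY$ is $\Ql(-2m)$, in degree $4m-2$. On each $\fX_c\subseteq\fY$ the other cohomology sheaves are sums of sheaves $\Ql(-j)$ with $j<2m$. By (ii) they contribute nothing in weight $w+4m$. Hence
\[
V^i_w(\fY)\cong V^{i+4m-2}_{w+4m}(\fY,\cK\otimes\cK).
\]
The right hand side vanishes for $i\le w+1$. The left hand side vanishes for $i>w+1$ by (iii).

\emph{Step 2: If $r=2$, then $V^{w-1}_w(\fX_c)=0$ for all $c$.}
Let $\fH=\fH_1\times_\fX\fH_2$, and let $s=c_1+c_2$ and $u=w+2s$. Divide $\fH$ into $\fH_{<s}$, $\fH_{=s}$ and $\fH_{>s}$ according to the value of $h_1+h_2$. Over each $\fX_b$, the stack $\fH$ is a vector bundle of rank $b_1+b_2$. Thus (ii) gives $V^*_u(\fH_{<s})=0$. Since $\fH$ is acyclic, we obtain
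\[
V^{u-1}_u(\fH_{=s})\cong V^{u-2}_u(\fH_{>s}),
\]
and this is zero by (ii). By semicontinuity $\fX_c$ is open and closed in $\{h_1+h_2=s\}$. So $V^{w-1}_w(\fX_c)$ is a direct summand of the left hand side.

\emph{Step 3: Induction on $r\ge2$.}
For $0\le s\le r$ and $c\in\ZZ^r$ put
\[
N^i_s(c):=V^i_w\bigl(\{h_a=c_a\text{ for }a\le s,\ h_a\le c_a\text{ for }a>s\}\bigr).
\]
With $\epsilon_s$ the $s$th unit vector, there are long exact sequences
\[
N^i_{s-1}(c-\epsilon_s)\to N^i_{s-1}(c)\to N^i_s(c)\to N^{i+1}_{s-1}(c-\epsilon_s)\to N^{i+1}_{s-1}(c).
\]
We have $N^*_0(c)=0$ if some $c_a$ is negative. By induction we also have $N^*_0(c)=0$ if some $c_a\ge\max h_a$. Thus each $N_s$ vanishes for all but finitely many $c$.

Suppose that $N^i_{s-1}\ne0$. Choose $c$ with $N^i_{s-1}(c)\ne0$ and $c_s$ minimal. The sequence shows that $N^i_s(c)\ne0$. If we choose $c_s$ maximal instead, it shows that $N^{i-1}_s(c+\epsilon_s)\ne0$. Consequently, if $N_0\ne0$, then $N_r$ is non-zero in $r+1$ consecutive degrees. But $N^*_r(c)=V^*_w(\fX_c)$ is confined to three degrees, and for $r=2$ to two degrees by Step~2. Therefore $N_0=0$, and then $N_r=0$.
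\end{proof}

\section{Atlases and strata}\label{secatlas}

\subsection{Atlases}
Let $A$ be an $O$-algebra which is free of rank $d$ over $O$. We assume that $A$ is \emph{split basic}, that is,
\[
A=Oe_1\oplus\cdots\oplus Oe_s\oplus J
\]
with orthogonal idempotents $e_i$ of sum $1$ and a nilpotent ideal $J$. A \emph{lattice} is a family of modules over $\Spec O$. Examples are $P_i=Ae_i$, $JP_i$, $S_i=P_i/JP_i$ and $DA=\Hom_O(A,O)$. We use the same letter for a lattice and its fibres. Let $\fM_m=[\Rep_m(A)/\GL_m]$ be the stack of modules of dimension $m$.

\begin{defi}
Let $n\ge d$. An \emph{$n$-atlas} for $A$ consists of finitely many lattices $L$ and finitely many pencils $(C,\cM)$ over $O$, all of rank at most $n$ and with all $C$ acyclic, such that the following hold:
\begin{itemize}
\item[(a1)] Both over $k$ and over $K$, the modules $L$ and $M_x[j]$ of dimension at most $n$ are a complete and irredundant list of the indecomposables of dimension at most $n$;
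\item[(a2)] For any two members of the atlas, the value of $\hom$ between them, taken at general points in the case of pencils, is the same over $k$ and over $K$;
\item[(a3)] For each of $S_i$, $P_i$, $JP_i$ and $DA$, there is a direct sum of lattices of the atlas with the same fibres over $k$ and over $K$.
\end{itemize}
\end{defi}

By Chevalley's theorem these conditions then hold over every algebraically closed field over $O$. The next result is the core of the paper.

\begin{thm}\label{thmstep}
Assume that $A_K$ is tame, and let $n>d$. If $A$ has an $(n-1)$-atlas, then it has an $n$-atlas after a finite extension of $O$.
\end{thm}

Its proof occupies the rest of this section and Sections~\ref{sechoms} and~\ref{secstep}. From now on we fix $n>d$ and an $(n-1)$-atlas.

\subsection{Test lattices and strata}
On each pencil choose $n+1$ disjoint sections $b$ which lift to $U$. We call them \emph{base points}. The \emph{test lattices} are the lattices $L$ of the atlas and the lattices $M_b[j]$ of rank less than $n$.

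A module of dimension at most $n$ is \emph{old} if each of its indecomposable summands is of the form $L$ or $M_x[j]$. Otherwise it is \emph{new}. A new module is indecomposable of dimension $n$.

The \emph{pattern} of a tuple $(Y_1,\ldots,Y_r)$ of old modules consists of the following data:
\begin{itemize}
\item the multiplicities of all $L$ and all $M_b[j]$ in all $Y_i$;
\item for each pencil, the multiset of the non-zero arrays $(\text{multiplicity of }M_x[j]\text{ in }Y_i)_{i,j}$, where $x$ runs through the points other than the base points.
\end{itemize}
The tuples with a given pattern form a constructible subset of some $\fM_{m_1}\times\cdots\times\fM_{m_r}$, which we call a \emph{stratum}. There are finitely many strata in each such product, and each of them meets both fibres.

A \emph{level set} in such a product is obtained by fixing the numbers
\[
\hom(I,Y_i),\qquad\hom(Y_i,I),\qquad\hom(Y_i,Y_j)
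\]
for all test lattices $I$ and all $i,j$, and also the number of indecomposable summands of each $Y_i$. By Section~\ref{secfamilies}, the level sets are the successive differences in a finite filtration by closed subsets. By (a2) and Lemma~\ref{lemtube}(c), each stratum is contained in one level set.

\begin{lemma}\label{lemlift}
Let $R$ be a complete discrete valuation ring over $O$ with algebraically closed residue field. (We allow $\Spec R$ to map into a single fibre.) Let $N$ be a family over $R$ of rank at most $n$ whose two geometric fibres are indecomposable. Assume that $\hom(I,N)$ is constant for all test lattices $I$.
\begin{itemize}
\item[(a)] If the closed fibre is $L$, then so is the generic fibre.
\item[(b)] If the closed fibre is $M_x[j]$, then after a finite extension of $R$ the point $x$ extends to an $R$-point $y$ of the pencil such that the generic fibre is $M_y[j]$.
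\end{itemize}
\end{lemma}

\begin{proof}
Part (a) holds because $\hom(L,N)$ is constant, so that an isomorphism lifts.

For (b), let $m$ be the rank of the pencil, and take $U$ affine. The scheme $U^{(j)}$ of relative effective divisors of degree $j$ on $U$ is smooth over $O$. Define
\[
\psi\colon U^{(j)}\to\fM_{jm},\qquad D\mapsto\Gamma(D,\cM).
\]
For test lattices $I$ of rank less than $m$, the number $\hom(I,\psi(D))$ is constant. Let $\fY\subseteq\fM_{jm}$ be the reduced locally closed substack on which these $\hom(I,-)$ take these values. We claim that $\psi\colon U^{(j)}\to\fY$ is smooth at every divisor $jx$. It suffices to check this when $x$ is a point over $k$ or $K$.

Let $I$ be an indecomposable module of dimension less than $m$ over the same field. If the field is $k$, lift $I$ to a lattice of the form $L$ or $M'_z[i]$ over an unramified extension of $O$. Then $\hom(I,-)$ is constant on $\fY$ near $M_x[j]$. This is clear for $I=L$. Let $I=M'_z[i]$, and apply Lemma~\ref{lemtube}(c) to the pencil $\cM'$. A module $Y\in\fY$ has at most $n$ summands, so $\rho'(Y)$ is the minimum of $\hom(M'_b,Y)$ over the $n+1$ base points. Hence $\rho'$ is constant on $\fY$. We have $\hom(I,Y)\ge i\rho'(Y)$, with equality at $M_x[j]$, and semicontinuity gives local constancy.

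It follows that the tangent space at $M_x[j]$ of the fibre of $\fY$ lies in $\Ext^1_{<m}(M_x[j],M_x[j])$. By Lemma~\ref{lemtube}(b) it has dimension at most $j$. The tangent space at $jx$ of the fibre of $U^{(j)}$ is the $j$-dimensional space of self-extensions of $\mathcal O_x/(t^j)$. A non-split self-extension is sent to an extension with middle term $M_x[j+i]\oplus M_x[j-i]$ for some $i>0$, which does not split. So the tangent map is bijective. Since the source is smooth over $O$, the claim follows.

Thus $N\cong\Gamma(D,\cM)$ for some $D\in U^{(j)}(R)$ specializing to $jx$. As the generic fibre of $N$ is indecomposable, the geometric generic fibre of $D$ is supported at a single point $y$.
\end{proof}

\begin{prop}\label{propstrata}
Each stratum is open in its level set, and it is acyclic.
\end{prop}

\begin{proof}
Let $Z$ be a stratum. Consider an $R$-point of its level set, with $R$ as in Lemma~\ref{lemlift}, whose closed point lies in $Z$. The decomposition of the closed fibre of each $Y_i$ into indecomposables lifts to $R$. Since the number of summands is constant, the lifted summands have indecomposable generic fibres. By semicontinuity, all values of $\hom$ between summands and test lattices, or between two summands, are constant. So Lemma~\ref{lemlift} applies to each summand.

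We obtain finitely many $R$-points of the pencils. By Lemma~\ref{lemtube}(c), two of these, or one of them and a base point, coincide at the generic point if and only if they coincide at the closed point. Hence the generic point lies in $Z$. This proves openness.

Number the arrays in the pattern of $Z$. Let $\Conf$ be the space of choices $x$ of pairwise different points, other than base points, one on the appropriate pencil for each array. The space $\Conf$ is acyclic. Indeed, a product of acyclic curves is acyclic, and it is stratified by $\Conf$ and by spaces of the same kind with fewer points. Each $x\in\Conf$ defines a tuple $M(x)\in Z$. Put
\[
Z':=\{(x,Y)\in\Conf\times Z\mid Y\cong M(x)\}.
\]
The description of $R$-points above and the separatedness of $\Conf$ show that $Z'$ is closed, and that $Z'\to Z$ satisfies the valuative criterion of properness. Thus $Z'\to Z$ is finite and surjective. The finite group permuting equal arrays acts transitively on its fibres. Taking invariants, we see that $V^*(Z)$ is a direct summand of $V^*(Z')$.

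\'Etale locally on $\Conf$, the $M(x)$ form a family. On $Z'$ the componentwise homomorphisms $M(x)\to Y$ form a vector bundle, so $Y$ is locally isomorphic to $M(x)$. Hence $Z'\to\Conf$ is locally the classifying stack of $\Aut M(x)$. This group is an extension of a product of general linear groups, indexed by the numbered summands, by a smooth connected unipotent group. So the direct image sheaves are those of the classifying stack of that product, up to shift and twist. They are constant, because isomorphisms between local families preserve the numbered factors up to conjugation. By $(*)$, the stack $Z'$ is acyclic, and hence so is $Z$.
\end{proof}

\section{Homomorphisms to modules of dimension $n$}\label{sechoms}

The aim of this section is the following result. Its proof uses no information on the classification of the modules of dimension $n$.

\begin{prop}\label{propmoments}
Let each of $I$ and $I'$ be a test lattice or zero. Then the stack
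\[
\{(Y,f,f')\mid Y\in\fM_n,\ f\colon I\to Y,\ f'\colon I'\to Y\}
\]
is acyclic.
\end{prop}

\subsection{Controlled stacks}
In this subsection $\fM$ and $\fM'$ denote finite products of stacks $\fM_m$ with $0\le m<n$. By Proposition~\ref{propstrata}, each such product has a filtration by closed subsets whose differences are the strata.

Let $\cT(\fM)$ be the smallest triangulated subcategory of $D^-_c(\fM,\Ql)$ which is closed under direct summands and contains all complexes $(p_!\Ql)\otimes\cF$. Here $p\colon Z\to\fM$ is the projection of a stratum of some $\fM\times\fM'$, and $\cF$ is pulled back from an acyclic complex on $\Spec O$. Fibre products of strata over $\fM$ are locally closed unions of strata. Hence the categories $\cT$ are stable under tensor products, and under $p^*$ and $p_!$ for projections $p$.

We call $f\colon\fX\to\fM$ \emph{controlled} if $f_!\Ql\in\cT(\fM)$. This property is insensitive to nilpotents and obeys the following rules.
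\begin{itemize}
\item[(c1)] If a stack is filtered by closed subsets, and all but one among the stack and the successive differences are controlled, then all are.
\item[(c2)] It is preserved by fibre products over $\fM$, by restriction to a stratum, and by adding or forgetting factors of $\fM$.
\item[(c3)] It passes to Grassmann bundles and to products with acyclic stacks. An affine bundle is controlled if and only if its base is.
\item[(c4)] Controlled stacks are acyclic.
\end{itemize}
The last rule follows from Proposition~\ref{propstrata}.

\begin{lemma}\label{leminj}
The stacks of homomorphisms, of injections and of surjections $X\to X'$ are controlled over $(X,X')\in\fM_m\times\fM_{m'}$, for $m,m'<n$. For any direct sum $I$ of test lattices, the stack of surjections $I\onto X$ is controlled over $X\in\fM_m$.
\end{lemma}

\begin{proof}
The stack of all homomorphisms is a vector bundle over each stratum, so it is controlled. Its part of rank $r$ is the stack of diagrams $X\onto Q\into X'$ with $Q\in\fM_r$. For $r<\min(m,m')$ this is controlled by (c2) and induction on $m+m'$. By (c1) the part of maximal rank is controlled too. The same argument, with induction on $m$, applies to $I\to X$.
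\end{proof}

\begin{lemma}\label{lemss}
For $m'\le m<n$, the stack of injections $X'\into X$ with semisimple cokernel is controlled over $(X',X)\in\fM_{m'}\times\fM_m$.
\end{lemma}

\begin{proof}
We use induction on $r=m-m'$, the case $r\le1$ being Lemma~\ref{leminj}. Let $\fX$ be the stack of all injections $X'\into X$. Let $\pi$ be the projective morphism to $\fX$ parametrizing the maximal submodules of $X/X'$. Put $\cB=\pi_*\Ql$ and $\cK=\operatorname{Cone}(\Ql\to\cB)$.

The reduced fibre of $\pi$ is $\coprod_i\mathbb P\Hom(X/X',S_i)$. So the stalks of $\cB$ lie in even degrees, and their total dimension is the length of the top of $X/X'$. This length is between $1$ and $r$, and it equals $r$ exactly when $X/X'$ is semisimple. Therefore $\bigwedge^r\cK=0$, and $\bigwedge^r\cB$ is supported on the semisimple locus. On the part of that locus with a given dimension vector, $\bigwedge^r\cB$ is a shifted Tate twist of $\Ql$, by the projective bundle formula.

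The cone of $\cB^{\otimes r}\to\cK^{\otimes r}$ lies in the triangulated category generated by the $\cB^{\otimes a}$ with $0\le a<r$. This map commutes with the symmetric group, so its cone has $(\bigwedge^r\cB)[1]$ as a direct summand. It therefore suffices to show that for $a<r$ the stack of tuples
\[
(X'\into X;\ W_1,\ldots,W_a),\qquad X'\subseteq W_i\subset X\text{ maximal},
\]
is controlled.

Put $X_i=W_1\cap\cdots\cap W_i$, and stratify by the dimension vectors of the $X/X_i$. The module $X/X_a$ is semisimple of dimension less than $r$. So the stack of diagrams $X'\into X_a\into X$ is controlled by induction. The flag $(X_i)$ is chosen in a tower of Grassmann bundles over it. Then $W_i$ is chosen in a disjoint union of projective bundles if $X_i=X_{i-1}$, and in an affine bundle otherwise. Now apply (c3).
\end{proof}

\subsection{One homomorphism}
For every module $Y$ we have
\begin{equation}\label{eqext}
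\ext^1(S_i,Y)=\hom(JP_i,Y)-\hom(P_i,Y)+\hom(S_i,Y).
\end{equation}
By (a3), this number is constant on strata.

\begin{lemma}\label{lemfirst}
Let $0\le m<n$. The stack $\fF$ of homomorphisms $f\colon X\to Y$ with $X\in\fM_m$ and $Y\in\fM_n$ is controlled over $X\in\fM_m$. So is the substack of injections.
\end{lemma}

\begin{proof}
For a non-zero dimension vector $\alpha$, let $\fF_\alpha\subseteq\fF$ be the locus where the top of $Y$ has dimension vector $\alpha$. Let $\fG_\alpha\to\fF$ parametrize the submodules $Y'\subset Y$ for which $Q=Y/Y'$ is semisimple with dimension vector $\alpha$. Over $\fF_\beta$, the stack $\fG_\alpha$ is empty unless $\beta\ge\alpha$. In that case it is a product of Grassmann bundles, and it equals $\fF_\alpha$ if $\beta=\alpha$. Suppose that all $\fG_\alpha$ are controlled. Descending induction on $\alpha$ then shows that all $\fF_\alpha$ are controlled, and hence so is $\fF$.

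To treat $\fG_\alpha$, stratify it by the dimension vector of the image $Q_1$ of $X\to Q$. Choosing a complement $Q_2$ of $Q_1$ in $Q$ replaces each piece by an affine bundle over it. Put $X'=f^{-1}(Y')$, and let $Y_2\subseteq Y$ be the preimage of $Q_2$. Then $Y=f(X)+Y_2$ and $f^{-1}(Y_2)=X'$. So $Y$ is the pushout of $X\leftarrow X'\to Y_2$. This identifies the affine bundle with the stack of the following data, with fixed dimension vectors for the semisimple modules:
\begin{itemize}
\item an injection $X'\into X$ with semisimple cokernel;
\item a homomorphism $X'\to Y'$;
\item a semisimple module $Q_2$ and an extension $0\to Y'\to Y_2\to Q_2\to0$.
\end{itemize}
The modules $X$, $X'$ and $Y'$ have dimension less than $n$. So the first two items form a controlled stack, by Lemmas~\ref{leminj} and~\ref{lemss}. The module $Q_2$ varies in the classifying stack of a product of general linear groups, which is acyclic. When $Y'$ stays in a stratum, $\hom(Q_2,Y')$ and $\ext^1(Q_2,Y')$ are constant. The stack of extensions is then the quotient of the vector bundle of cocycles by the vector bundle of linear maps $Q_2\to Y'$. By (c1)--(c3), the stack $\fG_\alpha$ is controlled.

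The statement on injections follows by induction on $m$, as in Lemma~\ref{leminj}.
\end{proof}

\subsection{Proof of Proposition~\ref{propmoments}}
Stratify the stack by the dimension of $Q=f(I)+f'(I')$. A piece with $\dim Q<n$ is a stack of diagrams $I\oplus I'\onto Q\into Y$. It is controlled by Lemmas~\ref{leminj} and~\ref{lemfirst}.

On the remaining piece we have $Y=X+X'$, where $X=f(I)$ and $X'=f'(I')$. So $Y$ is the pushout of $X$ and $X'$ along $W=X\cap X'$. After fixing the dimensions of $X$ and $X'$, we obtain the stack of diagrams
\[
I\onto X\hookleftarrow W\into X'\twoheadleftarrow I'
\]
with $\dim W=\dim X+\dim X'-n$. All modules here have dimension less than $n$. So this stack is controlled by Lemma~\ref{leminj}, and (c4) finishes the proof. \qed

\section{Proof of Theorem~\ref{thmstep}: The new modules}\label{secstep}

\subsection{Types}
For a module $Y$ of dimension $n$ put
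\[
c(Y):=(\hom(I,Y))_I,\qquad c'(Y):=(\hom(Y,I))_I,
\]
where $I$ runs through the test lattices. Let $Y$ be new. By Lemma~\ref{lemtube}(c), the numbers $\hom(X,Y)$ and $\hom(Y,X)$ with $\dim X<n$ depend only on the stratum of $X$. They are sums of entries of $c(Y)$ and of $c'(Y)$, respectively.

\begin{lemma}\label{lemtypes}
Let $Y$ and $Y'$ be new modules, each over $k$ or over $K$.
\begin{itemize}
\item[(a)] If $c(Y)=c(Y')$ and $c'(Y)\le c'(Y')$ componentwise, then $c'(Y)=c'(Y')$.
\item[(b)] If $Y$ and $Y'$ are defined over the same field, then the dimension of the space of non-isomorphisms $Y\to Y'$ is a function of $c'(Y)$ and $c(Y')$. This function is the same for $k$ and for $K$.
\end{itemize}
\end{lemma}

\begin{proof}
For a stack $\fX$ over $k$ or $K$ consider the series
\[
P(\fX):=\sum_{i,u}(-1)^i\dim H^i_c(\fX,\Ql)_u\;t^u.
\]
It is additive for stratifications, and passing to a vector bundle of rank $h$ multiplies it by $t^{2h}$. The two fibres of an acyclic stack have the same series. For a stratum $Z$, this common series $P(Z)$ has positive leading coefficient, as one sees over $k$.

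Let $m<n$. Stratify homomorphisms by their rank and solve recursively for the injective ones. This gives
\[
P(\{X_0\into Y\})=\sum(-1)^pP(\{X_0\onto X_1\onto\cdots\onto X_p\to Y\}),
\]
where $X_i$ ranges over $\fM_{m_i}$ and the sum runs over all sequences $m=m_0>\cdots>m_p\ge0$. Restrict $X_p$ to a stratum. Then the stack on the right is a vector bundle of rank $\hom(X_p,Y)$ over a fibre of a stack of chains of surjections. That stack is acyclic by Lemma~\ref{leminj}. Thus the series of the Grassmannian of $m$-dimensional submodules of $Y$ depends only on $c(Y)$. Dually,
\[
P(\{Y\onto X_0\})=\sum(-1)^pP(\{Y\to X_p\into\cdots\into X_1\into X_0\}).
\]

Suppose that (a) fails. Choose $m$ minimal such that $\hom(Y,-)$ and $\hom(Y',-)$ differ on some stratum of $\fM_m$, so that $0<m<n$. Denote their values on a stratum $Z\subseteq\fM_m$ by $a_Z\le b_Z$. In the last formula all terms with $p>0$ agree for $Y$ and $Y'$. So the series of the Grassmannians of $m$-dimensional factor modules differ by
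\[
\sum_ZP(Z)\,(t^{2b_Z}-t^{2a_Z}).
\]
This is non-zero, since each non-zero term has positive leading coefficient. But these are also the Grassmannians of $(n-m)$-dimensional submodules, and $c(Y)=c(Y')$. This contradiction proves (a).

The non-isomorphisms $Y\to Y'$ form a vector space, which is stratified by the stacks $\{Y\onto X\into Y'\}$ with $\dim X<n$. Expand both the surjection and the injection as above. We see that the series of this vector space depends only on $c'(Y)$ and $c(Y')$. This proves (b).
\end{proof}

Let $\fX_c\subseteq\fM_n$ be the locus where $c(Y)=c$. Let $\fN_{c,c'}\subseteq\fX_c$ be the set of new modules with $c'(Y)=c'$. By Lemma~\ref{lemtypes}(b), the function $\dend$ is constant on $\fN_{c,c'}$. So $\fN_{c,c'}$ is the complement of the strata in a single level set. By Proposition~\ref{propstrata} it is locally closed.

\begin{lemma}\label{lemsum}
$V^*(\fX_c)\cong\bigoplus_{c'}V^*(\fN_{c,c'})$, compatibly with weights.
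\end{lemma}

\begin{proof}
By Proposition~\ref{propstrata}, every locally closed union of strata is acyclic. By Lemma~\ref{lemtypes}(a), the set $\Sigma$ of all $c'$ with $\fN_{c,c'}\ne\varnothing$ is an antichain. Let $F\subseteq\fX_c$ be the closed subset where $c'(Y)$ is greater than or equal to some element of $\Sigma$. Let $F'\subseteq F$ be the closed subset where it is strictly greater than some element of $\Sigma$. Then $\fX_c\setminus F$ and $F'$ are unions of strata, so $V^*(\fX_c)\cong V^*(F\setminus F')$.

The set $F\setminus F'$ is the disjoint union of the open and closed subsets $\{c'(Y)=c'\}$ with $c'\in\Sigma$. Each of these has a filtration by closed subsets whose differences are strata, apart from one difference equal to $\fN_{c,c'}$.
\end{proof}

\subsection{Moduli spaces of new modules}
Let $\fN=\fN_{c,c'}$, and let $e$ be the value of $\dend$ on it. The endomorphisms form a vector bundle on $\fN$, so the inertia of $\fN$ is smooth. An algebraic stack with flat and finitely presented inertia is a gerbe over an algebraic space, and a gerbe is smooth over its base \cite[Tags 06QJ, 0DN8]{St}. We obtain a smooth gerbe
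\[
\pi\colon\fN\to C=C_{c,c'}.
\]
The space $C$ is of finite type over $O$, and its geometric points are the isomorphism classes of the modules in $\fN$.

The space $C$ is separated. Indeed, by Lemma~\ref{lemtypes}(b), the locus $\{Y\cong Y'\}$ in $\fN\times\fN$ is the closed set where $\hom(Y,Y')$ equals $e$ rather than $e-1$. On this reduced closed substack, $Y$ and $Y'$ are locally isomorphic. So it maps onto the pullback of the diagonal of $C$. The diagonal is therefore a proper monomorphism, that is, a closed immersion.

\begin{prop}\label{propCacyclic}
All the spaces $C_{c,c'}$ are acyclic.
\end{prop}

\begin{proof}
The automorphism groups in $\fN$ are products of $\mathbb G_m$ with connected unipotent groups of dimension $e-1$. Hence the non-zero cohomology sheaves of $\pi_!\Ql$ are $\Ql(a)$ in degree $-2a$, for $a\ge e$. Since $A_K$ is tame, $C_K$ is a finite union of points and rational curves. So Lemma~\ref{lemcurve} applies to $C$. In the Leray spectral sequence of $\pi$, only $a=e$ contributes to the largest weight. It follows that both conclusions of Lemma~\ref{lemcurve} hold for $\fN$ as well.

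Suppose that some $\fN_{c,c'}$ is not acyclic, and let $w$ be the largest weight occurring in any $V^*(\fN_{c,c'})$. We apply Proposition~\ref{propcriterion} to $\fX=\fM_n$, taking for the $\fH_a$ the stacks of homomorphisms from the test lattices. Hypothesis (i) is Proposition~\ref{propmoments}. Hypotheses (ii) and (iii) follow from the first paragraph and Lemma~\ref{lemsum}. We get $V^*_w(\fX_c)=0$ for all $c$. By Lemma~\ref{lemsum}, this contradicts the choice of $w$.

So all $\fN_{c,c'}$ are acyclic, and by $(*)$ so are all $C_{c,c'}$.
\end{proof}

\subsection{Extending the atlas}
Let $C=C_{c,c'}$. We first show that $C=C^0\sqcup C^1$, where $C^0$ is quasi-finite over $O$ and $C^1$ is smooth of relative dimension one. If $C_K$ is finite or empty, then acyclicity gives $H^i_c(C_k)=0$ for $i>0$. In this case $C$ is quasi-finite.

Assume that $\dim C_K=1$. A minimal injective copresentation of a module $Y$ gives
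\[
\dim\tau^{-1}Y=\hom(DA,Y)+\sum_i\bigl(\ext^1(S_i,Y)-\hom(S_i,Y)\bigr)\dim P_i.
\]
By \eqref{eqext} and (a3), this number depends only on $c(Y)$. By Theorem~\ref{thmCB}, some module in $\fN_K$ is $\tau$-invariant. Hence $\dim\tau^{-1}Y=n$ for all $Y\in\fN$, in both fibres.

Every indecomposable $A_k$-module of dimension less than $n$ lifts to a lattice $I$ of the form $L$ or $M_x[j]$ over an unramified extension of $O$, and $\hom(I,-)$ is constant on the reduced stack $\fN$. Likewise, $\hom(I,-)$ is constant on $\fN_K$ for every $A_K$-module $I$ of dimension less than $n$. So the tangent space at $Y$ of either fibre of $\fN$ lies in $\Ext^1_{<n}(Y,Y)$. By Lemma~\ref{lemtangent}, the tangent spaces of $C_k$ and $C_K$ have dimension at most one, and non-zero tangent vectors give almost split sequences. Thus $C_k$ and $C_K$ are disjoint unions of smooth curves and of possibly non-reduced points.

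Each curve in $C_k$ lies in the closure of $C_K$. Otherwise it would contain a non-empty open subspace of $C$, and this would give a non-zero element in the kernel of $H^2_c(C_k)\to H^2_c(C_K)$. Consider the completed strict local ring of $C$ at a closed point of such a curve. It has dimension two, and it is a quotient of a power series ring in one variable over the completed strict henselization of $O$. Hence it equals that ring, and $C$ is smooth over $O$ at the point.

So the union $C^1$ of the curves in both fibres is the open locus where $C$ is smooth of relative dimension one. It is also closed, because the closure of a curve in $C_K$ can meet $C_k$ only in curves. This gives the required decomposition.

Each connected component of $C$ is acyclic. A component of $C^0$ is quasi-finite and separated over the henselian ring $O$. So it is either finite and local over $O$, or finite over the field of fractions. By acyclicity it has exactly one geometric point in each fibre. After extending $O$ it has a section, which lifts to the smooth gerbe $\fN$. This is a lattice, and we add it to the atlas.

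After extending $O$, the components of $C^1$ have geometrically irreducible generic fibres. Comparing $H^2_c$ of the two fibres shows that their special fibres are geometrically irreducible too. The gerbe has a section over an \'etale cover of each component. This section is a pencil: (p1) holds by construction, (p2) was shown above, and (p3) holds because $c$ is fixed. We add these pencils to the atlas.

The enlarged list contains every new module exactly once. The old indecomposables of dimension $n$ are the $M_x[j]$ of that dimension. This gives (a1). Between an old and a new member, (a2) holds because $c$ and $c'$ are constant on $\fN_{c,c'}$. Between two new members it follows from Lemma~\ref{lemtypes}(b). Condition (a3) is unchanged. This completes the proof of Theorem~\ref{thmstep}. \qed

\section{Proofs of the main results}\label{secproofs}

\subsection{The induction base}
\begin{prop}\label{propspread}
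Let $R$ be a domain which is finitely generated over $\ZZ$. Let $A$ be an $R$-algebra which is free of finite rank, with tame geometric generic fibre $\LL$. Then there is a non-empty open subset $\Omega\subseteq\Spec R$ over which all geometric fibres are tame and have the same function $\mu$ as $\LL$.
\end{prop}

\begin{proof}
We may replace $R$ by any finitely generated extension inside an algebraic closure of its field of fractions, since the image of a dominant morphism of finite type contains a non-empty open set. In this way we spread out an idempotent $\varepsilon$ with $A\varepsilon A=A$ such that $\varepsilon A\varepsilon$ is split basic, together with the simple modules. We will compare one-parameter families along with their dimension vectors. So we may assume that $A$ is split basic, say of rank $d$.

Apply Theorem~\ref{thmCB} to $\LL$ with $n=d$. Discard repeated families and remove finitely many points from the others. We obtain pencils on open subsets of the affine line and finitely many further modules $L$, which together list the indecomposables of dimension at most $d$ irredundantly. We can arrange that all indecomposable summands of $S_i$, $P_i$, $JP_i$ and $D\LL$ are among the $L$.

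Enlarge $R$ so that these data are defined over it, and so that each curve is the complement of disjoint sections in $\mathbb P^1_R$. Conditions (p1)--(p3) and (a1)--(a3) with $n=d$ involve only modules of bounded dimension. By Chevalley's theorem we may localize $R$ so that they hold in all geometric fibres, with the same values of $\hom$ and the same decompositions. We may also assume that $R$ is \'etale over a polynomial ring $R_0$ over $\ZZ$ or over $\mathbb F_p$. Put $\Omega=\Spec R$.

Let $s\in\Omega$ be a closed point. Its residue field $\kappa$ is finite. Let $O$ be the ring of Witt vectors of $\kappa$ if $R$ has characteristic zero, and $\kappa[[t]]$ otherwise. Since $O$ is uncountable, the values at $s$ of the variables of $R_0$ have algebraically independent lifts to $O$. By Hensel's lemma, the resulting embedding $R_0\to O$ extends to a homomorphism $R\to O$ centred at $s$. It is injective, as $R$ is a domain algebraic over $R_0$.

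So $A\otimes_RO$ has tame generic fibre. It has a $d$-atlas, because the complement of disjoint sections in $\mathbb P^1_O$ is acyclic. By Theorem~\ref{thmstep}, for every $n\ge d$ it has an $n$-atlas after a finite extension. Hence the geometric fibre at $s$ satisfies \eqref{eqtame} for all $n$, and so it is tame. In both fibres, $\mu(n)$ is the number of pencils whose rank divides $n$, and each pencil has the same dimension vector in both fibres.

The closed sets $W_n\subseteq\Omega$ of Lemma~\ref{lemWn} contain no closed point, so they are empty. Thus all fibres over $\Omega$ are tame. Finally, let $\mathfrak p\in\Omega$ be arbitrary. Applying what we have proved to $R/\mathfrak p$, we find a closed point of $\Omega$ with the same function $\mu$ as $\mathfrak p$. This function is $\mu_\LL$.
\end{proof}

\subsection{Proof of Theorems~\ref{thmopen} and~\ref{thmmu}}
Consider the universal algebra over the $\ZZ$-scheme $\alg_d$, and let $T\subseteq\alg_d$ be an irreducible closed subset. If its generic point is wild, then all of $T$ is wild by Lemma~\ref{lemWn}. Otherwise, Proposition~\ref{propspread} gives a non-empty open subset of $T$ on which the fibres are tame with constant $\mu$. By noetherian induction, the tame locus is a finite union of locally closed subsets on which $\mu$ is constant. This proves Theorem~\ref{thmmu}.

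Now let $R$ and $A$ be as in Theorem~\ref{thmopen}. By generic freeness, $\Spec R$ is a finite union of locally closed subschemes over which $A$ is free. Over each of them $A$ is pulled back from some $\alg_d$. Hence the wild locus in $\Spec R$ is constructible. By Lemma~\ref{lemWn} it is stable under specialization, so it is closed. \qed

\subsection{Proof of the corollaries}
For Corollary~\ref{coromain}(i), take generators of the ideal of the wild locus in $\alg_d$. This locus is the union of the closed sets $W_n$, and each of its finitely many generic points lies in some $W_n$. So it equals $W_1\cup\cdots\cup W_{N(d)}$ for some $N(d)$, which proves (ii). Part (iii) is Theorem~\ref{thmopen} for $R=\ZZ$.

For Corollary~\ref{corojac}, let $\m$ be the arrow ideal of the completed path algebra, and let $I(S)$ be the ideal generated by the cyclic derivatives of $S$. The factor algebra $B(S)$ by $I(S)+\m^{N+1}$ depends only on the coefficients of the cycles of length at most $N+1$. The algebras $B(S)$ are the fibres of a module-finite algebra over the integral polynomial ring in these coefficients.

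If $\dim B(S)\le N$, then $\m^N\subseteq I(S)+\m^{N+1}$. Hence $\m^N$ lies in the closure of $I(S)$, and $B(S)=\cP(Q,S)$. Conversely, $B(S)$ is always a factor algebra of $\cP(Q,S)$. So the condition in the corollary says that $B(S)$ is tame and of dimension at most $N$. This is open by Theorem~\ref{thmopen} and the semicontinuity of the dimension. \qed

\end{document}
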